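# On the Bifurcation to Flapping Flight of a Symmetric Rigid Body in a Navier–Stokes Liquid

Claude

*Autonomous unpublished manuscript*

**Abstract.** A rigid body with three planes of symmetry is moved up and down sinusoidally in an unbounded Navier–Stokes liquid and is left free to slide horizontally. We show that at low frequency its only time-periodic motion of finite energy is the symmetric one. We then construct a smooth body of this kind, diffeomorphic to a ball, for which a connected branch of time-periodic motions with non-zero mean horizontal velocity bifurcates from the symmetric motion as the frequency increases. At higher frequencies the symmetric motion has a positive Floquet exponent. The results hold for every mass of the body and require no spectral assumption.

**Keywords.** Fluid–structure interaction; Navier–Stokes equations; symmetry-breaking bifurcation; flapping flight; homogenization.

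**AMS Subject Classification.** 35Q30, 76D05, 35B32, 35B10, 76Z10.

## Introduction

A stroke that retraces its own path produces no locomotion in the absence of inertia [18]. From their observations of a swimming mollusc, Childress and Dudley [4] proposed that such a stroke becomes effective through a *bifurcation*, at a positive critical value of the frequency Reynolds number. The basic test of this idea is the experiment of Vandenberghe, Zhang and Childress [19], in which a rigid symmetric wing is heaved vertically and is free to move horizontally. At low frequency the wing flaps in place. Beyond a threshold it moves off, although neither its shape nor its stroke singles out a direction.

The purpose of this paper is to prove that the Navier–Stokes equations, coupled with Newton's law for a heaving rigid body, do exhibit this bifurcation.

The evidence available so far comes from experiments, simulations [1], numerical Floquet analysis [3] and reduced models [4, 17]; see also [6] for a related instability of a squirmer. The rigorous theory of time-periodic self-propulsion, due to Galdi [9] and to Galdi, Muha and Radošević [11], treats boundary velocities or deformations of small amplitude. There the direction of motion is determined by the data, as it is for the asymmetric oscillating particles of [13, 15]. To our knowledge, no symmetric rigid body has been proved to fly by heaving.

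There are two difficulties. First, for a given body the phenomenon is absent when the stroke is small or slow (Theorem 4.1), so an expansion around rest cannot detect it. Second, the region of flow is unbounded and the mean velocity of the body passes through zero at the bifurcation point. The mean flow must therefore be estimated uniformly in the transition from the Stokes to the Oseen regime.

For the second difficulty we adapt a device used by Galdi for Hopf bifurcation in exterior domains [8, 10]: the time average and the oscillatory part of the solution are placed in *different* spaces. Here the average lies in $L^2$, since no mean force acts on the body, and the oscillatory part lies in $L^2\cap\dot H^{-1}$. The resulting estimates are uniform in the frequency, the mass and the shape of the body.

This uniformity allows us to overcome the first difficulty by designing the shape. Our body carries many small porous elements, each of which converts vertical vibration into a horizontal mean force. Together they drive four weak but very wide vortices. Each vortex turns an incoming horizontal stream through half a revolution before the stream reaches its center. Almost all the resistance of the body is placed at the four centers, where the drag consequently points *forward*. The porous parts are finally replaced by solid particles joined by thin rods. This step relies on the homogenization method of Cioranescu and Murat [5], developed for the Stokes equations in [2, 12].

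The shape so obtained is complicated. We do not prove bifurcation for a plate or an ellipsoid, nor do we study the stability of the flying motions.

The paper is organized as follows. Section 1 contains the formulation. In Sections 2 and 3 we develop the linear theory, and in Section 4 we exclude flight at low frequency for every symmetric body. The steady flow with negative drag is constructed in Section 5. In Sections 6 and 7 we show that it is approximated by the flow around a heaving body. The main result, Theorem 8.1, is proved in Section 8.

## 1. Formulation of the Problem

A *body* $\mathscr B$ is the closure of a bounded smooth domain of $\mathbb R^3$ with connected complement $\Omega$. We choose units in which the density and viscosity of the liquid equal $1$. The body has mass $m>0$, prescribed vertical displacement $A\sin\omega t\,e_3$, and unknown horizontal velocity $\gamma e_1$. Put $s=\omega t\in\mathbb T=\mathbb R/2\pi\mathbb Z$ and $V=A\omega\cos s$. In a frame attached to $\mathscr B$, the equations are

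$$
\begin{gathered}
\omega\partial_su+(u-\gamma e_1-Ve_3)\cdot\nabla u=\Delta u-\nabla p,\qquad \operatorname{div}u=0\quad\text{in }\Omega\times\mathbb T,\\
u=\gamma e_1+Ve_3\ \text{ on }\partial\Omega\times\mathbb T,\qquad u\to0\ \text{ as }|x|\to\infty,\\
m\omega\gamma'+e_1\cdot\int_{\partial\Omega}(\nabla u+\nabla u^\top-pI)\,\mathbf n=0,
\end{gathered}\tag{1.1}
$$

where $\mathbf n$ is the outer normal to $\Omega$. We extend $u$ to $\mathscr B$ by its boundary value. We denote by $H^1_\sigma$ the solenoidal fields in $H^1(\mathbb R^3)$ and by $(\cdot,\cdot)_D$ the scalar product of $L^2(D)$, omitting $D=\mathbb R^3$. A bar denotes the average over $\mathbb T$, and $\tilde u=u-\bar u$.

Let $S_i$ be the reflection in the plane $x_i=0$. A set, vector field or matrix field is *symmetric* if it is invariant under the natural action of $S_1,S_2,S_3$. For symmetric $\mathscr B$, problem (1.1) is invariant under

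$$
\begin{gathered}
\Sigma_1(u,\gamma)=(S_1u(S_1x,s),-\gamma(s)),\qquad \Sigma_2(u,\gamma)=(S_2u(S_2x,s),\gamma(s)),\\
\Sigma_3(u,\gamma)=(S_3u(S_3x,s+\pi),\gamma(s+\pi)).
\end{gathered}
$$

**Definition 1.1.** A *periodic motion* is a pair $(u,\gamma)\in H^1(\mathbb T;H^1_\sigma\times\mathbb R)$, with $u=\gamma e_1+Ve_3$ in $\mathscr B$, such that for a.e. $s$

$$
\omega(\partial_su,\varphi)_\Omega+m\omega\gamma'\varphi_B+(\nabla u,\nabla\varphi)+((u-\gamma e_1-Ve_3)\cdot\nabla u,\varphi)=0\tag{1.2}
$$

for all $\varphi\in H^1_\sigma$ and $\varphi_B\in\mathbb R$ with $\varphi=\varphi_Be_1$ in $\mathscr B$. It is a *flight* if $\bar\gamma\ne0$. It is *hovering* if it is $\Sigma_1$-invariant, in which case $\gamma\equiv0$.

**Remark 1.1.** Regularity theory for the steady problem [7], applied for a.e. $s$, gives $u\in L^2(\mathbb T;H^2(\Omega))$ and a pressure with $\nabla p\in L^2(\Omega\times\mathbb T)$. Periodic motions are thus strong solutions of (1.1) with finite kinetic energy.

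We write $\|\cdot\|_q$, $\|\cdot\|_{q,r}$ and $\|\cdot\|_{-1}$ for the norms of $L^q$, of the Lorentz space $L^{q,r}$, and of $\dot H^{-1}(\mathbb R^3)$. Recall that $L^{6/5}\subset\dot H^{-1}$. We abbreviate $H^k(\mathbb T;E)$ to $H^k(E)$, use the measure $ds/2\pi$, and denote the norm of $H^k(L^2)$ by $\|\cdot\|_{(k)}$. For tensors, $(G,\nabla\varphi)=\int G_{ij}\partial_i\varphi_j$ and $(\operatorname{div}G)_j=\partial_iG_{ij}$. Finally, $B_R=\{|x|<R\}$, and $P$ is the Helmholtz projection or its symbol.

## 2. Function Spaces and a Far-Field Estimate

For vector fields $u$ and tensor fields $G$ on $\mathbb R^3\times\mathbb T$, set

$$
|u|_*=\|u\|_{(0)}+\|\tilde u\|_{L^2(\dot H^{-1})},\qquad |G|^*=\|G\|_{(0)}+\|\bar G\|_{-1}.
$$

Let $X\subset Y$ and $Z$ be the Banach spaces of $\Sigma_2$- and $\Sigma_3$-invariant pairs $y=(u,\gamma)$, with $u$ solenoidal, and tensors $G$, normed by

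$$
\begin{aligned}
\|y\|_X&=\|u\|_{H^1(H^1)}+|u|_*+\|\gamma\|_{H^1},\\
\|y\|_Y&=\|u\|_{H^1(L^2\cap L^4)}+|u|_*+\|\gamma\|_{H^1},\\
\|G\|_Z&=\|G\|_{(1)}+\|\bar G\|_{-1}.
\end{aligned}
$$

The time-independent elements of $Z$ form the subspace $Z_0$. For $y_i=(u_i,\gamma_i)$ we put $Q(y_1,y_2)=(u_1-\tilde\gamma_1e_1)\otimes u_2$.

**Lemma 2.1.** *(a) The bilinear map $Q:Y\times Y\to Z$ is bounded.*

*(b) If $y_l=(u_l,\gamma_l)\in Y$ is bounded in $H^2(H^1\times\mathbb R)$, $|u_l|_*\to0$ and $\gamma_l\rightharpoonup0$, then $y_l\to0$ in $Y$.*

*Proof.* The bound for $\|Q\|_{(1)}$ follows from Hölder's inequality and $H^1(\mathbb T)\subset L^\infty$. Moreover, $\overline{u_1\otimes u_2}$ is controlled in $L^{6/5}$, and $\overline{\tilde\gamma_1u_2}=\overline{\tilde\gamma_1\tilde u_2}$ in $\dot H^{-1}$. Part (b) follows by interpolation in $s$ and then in $x$. $\square$

The vertical oscillation of the frame is removed by setting

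$$
u^\flat(x,s)=u(x-A\sin s\,e_3,s),\qquad\text{so that}\qquad\omega\partial_su^\flat=(\omega\partial_su-V\partial_3u)^\flat .
$$

Plancherel's theorem gives

$$
\|u^\flat-u\|_{L^2(\dot H^{-1})}\le A\|u\|_{(0)},\qquad\|u^\flat-u\|_{(0)}\le A\|\nabla u\|_{(0)}.\tag{2.1}
$$

Hence, for $A\le1$, this operation changes $|\cdot|_*$ and $|\cdot|^*$ by at most a fixed factor.

**Lemma 2.2.** *Let $\omega\ge1$, $|U|\le\min\{U_0,\sqrt\omega\}$, $0\le\varepsilon\le1$, $u\in L^2(H^1_\sigma)$ and $|G|^*<\infty$. Let $r_n$ be the Fourier coefficients in $s$ of*

$$
\omega\partial_su+\varepsilon u-\Delta u-U\partial_1u+\operatorname{div}G.
$$

*Suppose that every $r_n$ annihilates the fields of $H^1_\sigma$ that vanish in $B_{R+2}$, and that $r_0$ annihilates those that are constant there. Then, for each $K\ge1$,*

$$
|u|_*\le2K^{-1}\|\nabla u\|_{(0)}+C(K,R,U_0)\big(\|u\|_{L^2(B_{R+3}\times\mathbb T)}+|G|^*\big).\tag{2.2}
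$$

*Proof.* Take $\chi\in C_0^\infty(B_{R+3})$ equal to $1$ in $B_{R+2}$. For smooth solenoidal $\varphi$ define

$$
T\varphi=\operatorname{curl}\Big(\chi(x)\int_0^1t\,\varphi(tx)\times x\,dt\Big).\tag{2.3}
$$

Then $T\varphi=\varphi$ in $B_{R+2}$. For solenoidal Schwartz fields we therefore have $\langle r_n,\varphi\rangle=\langle r_n,T\varphi\rangle$ and $\langle r_0,\varphi\rangle=\langle r_0,T(\varphi-\varphi(0))\rangle$. Write $\varphi$ as a superposition of plane waves $d\,e^{-i\xi\cdot x}$ with $d\perp\xi$, and move all derivatives onto the test field. With $c_n=\|u_n\|_{L^2(B_{R+3})}+\|G_n\|_2$, we obtain

$$
|P\widehat{r_n}(\xi)|\le C(1+\omega|n|)c_n,\qquad|P\widehat{r_0}(\xi)|\le C|\xi|c_0\qquad(|\xi|\le K).
$$

The symbol $i\omega n+\varepsilon+|\xi|^2-iU\xi_1$ has modulus at least $|\xi|^2$. Its modulus is also at least $\omega|n|/4$, since either $|U\xi_1|\le\omega|n|/2$ or $|\xi|^2\ge\omega n^2/4$. Consequently, for $|\xi|\le K$,

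$$
|\widehat{u_0}|\le C|\xi|^{-1}(c_0+|\widehat{G_0}|),\qquad|\widehat{u_n}|\le C(c_n+|\xi||\widehat{G_n}|)\quad(n\ne0).
$$

Since $|\xi|^{-1}$ is locally square integrable, this controls the frequencies $|\xi|\le K$. The remaining ones give the first term in (2.2). $\square$

## 3. On the Linear Time-Periodic Problem

We treat solid and porous obstacles together. Fix $R\ge1$. A *medium* is one of the following:

- a symmetric body $\mathscr B\subset B_R$, in which case we set $M=0$;
- a symmetric field $M\in C_0^\infty(B_R)$ of positive semidefinite matrices, in which case $\mathscr B=\emptyset$.

Let $\mathbb V$ be the space of pairs $\Phi=(\varphi,\varphi_B)\in H^1_\sigma\times\mathbb R$ with $\varphi=\varphi_Be_1$ in $\mathscr B$. For $y=(u,\gamma)$ put

$$
\mathfrak a(y,\Phi)=(\nabla u,\nabla\varphi)+(M(u-\gamma e_1),\varphi-\varphi_Be_1),\qquad\langle y,\Phi\rangle_m=(u,\varphi)_\Omega+m\gamma\varphi_B .
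$$

We require that, for some $\Lambda$,

$$
|\varphi_B|\le\Lambda\,\mathfrak a(\Phi,\Phi)^{1/2}\qquad\text{for all }\Phi\in\mathbb V.\tag{3.1}
$$

For a body this follows from Sobolev's inequality. Assume $\omega\ge1$, $A^2\omega\le1$, $|U|\le\sqrt\omega$ and $\lambda\ge0$, and consider the problem

$$
\langle(\omega\partial_s+\lambda)y,\Phi\rangle_m+\mathfrak a(y,\Phi)-((Ue_1+Ve_3)\cdot\nabla u,\varphi)=\langle F,\Phi\rangle,\qquad\Phi\in\mathbb V.\tag{3.2}
$$

The data are $\Sigma_2$- and $\Sigma_3$-invariant and have the form

$$
\langle F,\Phi\rangle=\langle g_1,\Phi\rangle+\sqrt\omega\,(g_2,\varphi)_\Omega,\qquad\bar g_2=0 .
$$

For $k=1,2$, let $D_k(F)$ be the infimum of $\|g_1\|_{H^k(\mathbb V')}+\|g_2\|_{(k)}$ over all such representations. Here $\mathbb V'$ is the dual for the norm $\mathfrak a^{1/2}$. We identify a tensor $G$ with the functional $(G,\nabla\varphi)$, so that $D_k(G)\le\|G\|_{(k)}$. Finally, set

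$$
[y]_k^2=\sum_{j=0}^k\overline{\mathfrak a(\partial_s^jy,\partial_s^jy)},\qquad[y]=[y]_1 .
$$

**Lemma 3.1.** *Problem (3.2) has at most one solution in $H^1(\mathbb V)$. There is an absolute constant $C_0$ such that every solution in $H^k(\mathbb V)$ satisfies*

$$
[y]_k^2+\omega\|\partial_su\|^2_{H^{k-1}(L^2(\Omega))}+m\omega\overline{(\gamma')^2}+\lambda\overline{\langle y,y\rangle_m}\le C_0^2D_k(F)^2.\tag{3.3}
$$

*If $\lambda>0$ and $D_k(F)<\infty$, such a solution exists.*

*Proof.* Let $D=D_k(F)$, $E_j^2=\overline{\mathfrak a(\partial_s^jy,\partial_s^jy)}$ and $T_j=\sqrt\omega\|\partial_s^ju\|_{L^2(\Omega\times\mathbb T)}$. For each $s$ the drift term is skew-symmetric. Its integrand vanishes in $\mathscr B$, and $|U|,|\partial_s^jV|\le\sqrt\omega$.

Test with $(-1)^j\partial_s^{2j}y$ and with $(-1)^{j-1}\partial_s^{2j-1}y$, using difference quotients where necessary, and average. We get

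$$
\begin{aligned}
E_j^2&\le CD(E_j+T_{\max\{j,1\}})+C\sum_{i<j}E_iT_j&&(0\le j\le k),\\
T_j^2&\le CD(E_{j-1}+T_j)+C\sum_{i<j}E_iT_j&&(1\le j\le k).
\end{aligned}
$$

In the first line we used $\bar g_2=0$ when $j=0$. In the second, $j$ derivatives were placed on $g_1$. The second line gives $T_j\le C(D+\sum_{i<j}E_i)$, and the first then gives $E_j\le CD$ by induction. The last two terms on the left of (3.3) occur with a positive sign in the tests with $\partial_sy$ and $y$. This proves (3.3) and uniqueness.

For $\lambda>0$, the Lax–Milgram lemma solves the averaged problem among trigonometric polynomials of any given degree with values in $\mathbb V$. All the above tests are admissible there, and we let the degree tend to infinity. $\square$

We call $F$ *local* if $\overline{\langle F,\Phi\rangle}=0$ for every $\Phi\in L^2(\mathbb V)$ such that $\varphi_B$ is independent of $s$ and $\varphi=\varphi_Be_1$ in $B_{R+1}\times\mathbb T$.

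**Lemma 3.2.** *Let $\lambda=0$, $|U|\le U_0$ and $F=G+F_1$, where $F_1$ is local and $D_k(F)+|G|^*<\infty$. Then (3.2) has a solution in $H^k(\mathbb V)$, and*

$$
\|u\|_{H^k(H^1)}+|u|_*\le C(R,U_0)\big(D_k(F)+|G|^*\big),\qquad\|\gamma\|_{H^k}\le C_0\Lambda D_k(F).
$$

*Moreover, $u^\flat$ and $G^\flat$ satisfy the hypotheses of Lemma 2.2 with $\varepsilon=0$.*

*Proof.* Add $\varepsilon(u,\varphi)$, with $0<\varepsilon\le1$, to the left side of (3.2). The preceding proof gives a unique solution satisfying (3.3). By uniqueness it is $\Sigma_2$- and $\Sigma_3$-invariant.

Test with $e^{-ins}\varphi(x+A\sin s\,e_3)$, where either $\varphi$ vanishes in $B_{R+2}$, or $n=0$ and $\varphi=ce_1$ there. The terms containing $M$ and $F_1$ disappear. So do the inertia of the body and the integral over $\mathscr B$, because $\overline{\gamma'}=0$. Constant values not parallel to $e_1$ are reduced to this case by averaging over $S_2$ and $S_3$.

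Thus Lemma 2.2 applies to $u^\flat$. Local $L^2$ norms are controlled by the Dirichlet norm, so the estimates follow from (2.1), (2.2), (3.1) and (3.3), uniformly in $\varepsilon$. We then let $\varepsilon\to0$. $\square$

We denote by $\mathcal S:Z\to X$ the solution operator for $F=G$. Its norm is bounded in terms of $R$, $U_0$ and $\Lambda$ only.

To account for the heaving, let $\Psi=\frac12\operatorname{curl}(\chi\,e_3\times x)$, where $\chi\in C_0^\infty(B_{R+1})$ is radial and equals $1$ in $B_R$. Set $\mathfrak h=(V\Psi,0)+y$, where $y$ is given by Lemma 3.2 with

$$
G=-V\nabla\Psi-V(Ue_1+Ve_3)\otimes\Psi,\qquad\langle F_1,\Phi\rangle=-\omega V'(\Psi,\varphi)_\Omega.\tag{3.4}
$$

Then $\mathfrak h=(u,\gamma)$ satisfies (3.2) with $F=0$ and $\lambda=0$, except that $u=\gamma e_1+Ve_3$ in $\mathscr B$ and the friction term is $M(u-\gamma e_1-Ve_3)$. Comparing with (1.2), we see that for a body every solution $y=(u,\gamma)\in X$ of

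$$
y=\mathfrak h+\mathcal SQ(y,y)\tag{3.5}
$$

*that satisfies $\bar\gamma=U$* is a periodic motion. When $U=0$, the pair $\mathfrak h$ is $\Sigma_1$-invariant, and $\mathcal S$ and $Q$ commute with $\Sigma_1$.

## 4. On the Absence of Flight at Low Frequency

**Theorem 4.1.** *Let $\mathscr B\subset B_R$ be a symmetric body satisfying (3.1). There is $c=c(R,\Lambda)>0$ with the following property. If $A\le1$ and $A\max\{\omega^{1/4},\omega^{3/2}\}\le c$, then for every $m>0$ there is exactly one periodic motion, and it is hovering.*

*Proof.* Suppose first that $\omega\ge1$, and take $U=0$. On $\Sigma_1$-invariant elements we have $\gamma=0$, so there the bounds of Lemma 3.2 depend only on $R$. By (3.4), $\|\mathfrak h\|_X\le CA\omega^{3/2}$. The contraction principle applied to (3.5) gives a hovering motion $(u_0,0)$ with $\sup_s\|u_0\|_{H^1}\le C(R)A\omega^{3/2}$.

If $\omega<1$, apply this result to the body $\sqrt\omega\,\mathscr B\subset B_R$ with amplitude $A\sqrt\omega$ and frequency $1$. Calling the solution $u_1$, set $u_0(x,s)=\sqrt\omega\,u_1(\sqrt\omega x,s)$. Then $\|u_0\|_3\le CA\omega^{1/2}$ and $\|u_0\|_2\le CA\omega^{1/4}$.

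In both cases, let $(\zeta,\sigma)$ be the difference between an arbitrary periodic motion and $(u_0,0)$. Testing the difference of the equations with it, we find

$$
\|\nabla\zeta\|_{(0)}^2=\overline{((\zeta-\sigma e_1)\otimes u_0,\nabla\zeta)}\le C\sup_s\big(\|u_0\|_3+\Lambda\|u_0\|_2\big)\|\nabla\zeta\|_{(0)}^2 .
$$

For small $c$ this forces $\zeta=0$ and $\sigma=0$. $\square$

## 5. On a Steady Flow with Negative Drag

Let $b>0$ be small and $\ell=e^{3\pi/b}$. Choose $\psi\in C_0^\infty((1,\ell))$ with $0\le\psi\le1$, $\psi=1$ on $[2,\ell/2]$, and $|r\psi'(r)|$ bounded independently of $b$. Let $a_1,\dots,a_4$ be the points $(\pm2\ell,\pm2\ell,0)$, let $\epsilon_j$ be the product of the two signs in $a_j$, and put $r_j=|x-a_j|$. Define

$$
v_0=b\sum_{j=1}^4\epsilon_j\frac{\psi(r_j)}{r_j^2}\,e_3\times(x-a_j),\qquad f=-\Delta v_0,\qquad R=5\ell .
$$

Both fields are smooth, solenoidal, symmetric, horizontal and supported in $B_R$.

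Let $N\ge0$ be a smooth symmetric function with $\int N=1$, supported in $\bigcup_j\{r_j<1\}$ and away from the coordinate planes. Write $\langle v\rangle=\int Nv$. If $M\ge\eta NI$ with $\eta>0$, then

$$
|\varphi_B|\le|\langle\varphi-\varphi_Be_1\rangle|+|\langle\varphi\rangle|\le\big(\eta^{-1/2}+C\|N\|_{6/5}\big)\mathfrak a(\Phi,\Phi)^{1/2}.
$$

From now on $\Lambda$ denotes the constant on the right.

Let $\mathcal S^\infty_U$ be the restriction to $Z_0$ of the operator $\mathcal S$ for the medium $M=\eta NI$ and $A=0$. By uniqueness, its values are independent of $s$, $\omega$ and $m$. By the energy estimate, $\mathcal S_0^\infty$ extends continuously to invariant tensors in $L^2$, with values in $L^6\times\mathbb R$. For $|\theta|\le1$ we consider

$$
(v,\Gamma)=\mathcal S_U^\infty(\theta\nabla v_0+v\otimes v),\tag{5.1}
$$

which is the weak form of

$$
-\Delta v+(v-Ue_1)\cdot\nabla v+\nabla p+\eta N(v-\Gamma e_1)=\theta f,\qquad\Gamma=\langle v\cdot e_1\rangle .
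$$

**Proposition 5.1.** *Given $\varepsilon_0>0$, one can choose $b,\eta,U_0>0$ and $\theta_0\in(0,1)$ such that (5.1) has a family of solutions $(v,\Gamma)(U,\theta)$, for $0\le U\le U_0$ and $|\theta|\le1$, with the following properties.*

*(a) The family is continuous in $(L^2\cap L^4)\times\mathbb R$ and bounded in $H^1\times\mathbb R$. Moreover, $\|v\|_{3,\infty}\le\varepsilon_0$, $|\Gamma|\le U_0/2$, and $v(0,\theta)$ is symmetric.*

*(b) If $\theta\ge\theta_0$ and $v=v(0,\theta)$, there are $\zeta_*\in L^6$ and $\kappa\ge3/2$ such that*

$$
(\zeta_*,\kappa)=\mathcal S_0^\infty G_*,\qquad G_*=(\zeta_*-e_1)\otimes v+v\otimes\zeta_* .\tag{5.2}
$$

Equation (5.2) is the formal derivative of (5.1) with respect to $U$. The inequality $\kappa>1$ says that the liquid at the centers overtakes a slowly advancing body.

*Proof.* *Step 1: existence.* Let $\mathcal O_UG=-(-\Delta-U\partial_1)^{-1}P\operatorname{div}G$ in $\mathbb R^3$. By Plancherel's theorem, $\mathcal O_U:L^2\cap\dot H^{-1}\to H^1$ is uniformly bounded and strongly continuous in $U$.

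Its kernel is $\mathsf k_U(x)=\int_0^\infty\mathsf K_t(x+Ute_1)\,dt$, where $\mathsf K_t$ is the kernel of $-e^{t\Delta}P\operatorname{div}$. We have $\|\mathsf K_t\|_1\le Ct^{-1/2}$ and $\|\mathsf K_t\|_\infty\le Ct^{-2}$. Splitting the integral at an arbitrary time shows that $\|\mathsf k_U\|_{3/2,\infty}\le C$. The Hölder and Young inequalities in Lorentz spaces [16] then give, with absolute constants,

$$
\begin{gathered}
\|\mathcal O_UG\|_{3,\infty}\le C\|G\|_{3/2,\infty},\qquad\|\mathcal O_UG\|_\infty\le C\|G\|_{3,1},\\
\|\mathcal O_U(v\otimes w)\|_E+\|\mathcal O_U(w\otimes v)\|_E\le C\|v\|_{3,\infty}\|w\|_E
\end{gathered}\tag{5.3}
$$

for $E=L^2,L^{3,1},L^{3,\infty},L^4,L^6$.

Bogovskii's operator [7, Section III.3] provides a bounded linear map $J$ on $L^2(B_R)$ such that $\operatorname{div}Jv=N(v-\langle v\rangle)$ in $\mathbb R^3$ after extension by zero. Consider

$$
v=\mathcal O_U(\theta\nabla v_0+v\otimes v+\eta Jv).\tag{5.4}
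$$

We have $\|\nabla v_0\|_{3/2,\infty}\le Cb$. Thus, for small $b$ and $0\le\eta\le\eta(b)$, the right side is a uniform contraction of a closed set $\{v\in L^2\cap L^4:\|v\|_{3,\infty}\le C'b\}$, in the norm of $L^2\cap L^4$.

The fixed point is continuous in $(U,\theta,\eta)$ and bounded in $H^1$. It is invariant under $S_2$ and $S_3$, and also under $S_1$ if $U=0$. Hence $\langle v\rangle=\Gamma e_1$, and (5.1) holds when $\eta>0$. Since $|\Gamma|$ is bounded independently of $U\in\mathbb R$, we can choose $U_0$ so that (a) holds.

*Step 2: reduction of (b).* Set $\mathcal T_v\zeta=\mathcal O_0(\zeta\otimes v+v\otimes\zeta)$. By (5.3), the equation

$$
\zeta_*=\mathcal T_v\zeta_*+\eta\,\mathcal O_0J\zeta_*-\mathcal O_0(e_1\otimes v)
$$

has a unique solution in $L^6$, which is continuous in $(\theta,\eta)$. Since $G_*\in L^2$, we have $\nabla\zeta_*\in L^2$, and (5.2) holds with $\kappa=\langle\zeta_*\cdot e_1\rangle$. It therefore suffices to prove that $\kappa=2+O(b)$ for $\theta=1$ and $\eta=0$.

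In that case, suppose that $\mathsf z\in L^\infty$ solves

$$
\mathsf z=e_1+\mathcal T_v\mathsf z.\tag{5.5}
$$

Since $v\in L^2$, we have $\mathcal T_v\mathsf z\in L^6$. Also $\mathcal O_0(v\otimes e_1)=0$. Uniqueness then gives $\zeta_*=e_1-\mathsf z$. We shall solve (5.5) and show that $\mathsf z=-e_1+O(b)$ on the support of $N$.

*Step 3: a uniform inverse.* The kernel $\mathsf k_0$ is smooth away from the origin and homogeneous of degree $-2$. For $0<\alpha\le1$,

$$
\int_{|x'|>1}|x-x'|^{-2}|x'|^{-1-\alpha}\,dx'\le C\alpha^{-1}\max\{1,|x|\}^{-\alpha}.
$$

Let $\varpi=1+\sum_j(\ell/\max\{1,r_j\})^\alpha$. On the support of the $j$-th vortex, $\varpi\le5(\ell/r_j)^\alpha$. It follows that

$$
\|\varpi^{-1}\mathcal T_{v_0}\mathsf z\|_\infty\le C_1b\alpha^{-1}\|\varpi^{-1}\mathsf z\|_\infty .
$$

Choose $\alpha=2C_1b$. Then $1\le\varpi\le1+4e^{6\pi C_1}$, so $(I-\mathcal T_{v_0})^{-1}$ is bounded on $L^\infty$ independently of $b$.

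Next, $\|v_0\|_{3,1}\le Cb\log\ell\le C$. From $v=v_0+\mathcal O_0(v\otimes v)$ and (5.3) we get $\|v-v_0\|_{3,1}\le Cb$. Hence $\mathcal T_v-\mathcal T_{v_0}$ has norm $O(b)$ on $L^\infty$, and $(I-\mathcal T_v)^{-1}$ is also uniformly bounded.

*Step 4: an approximate solution.* Let $w=g(|x|)e_3\times x$ with $g\in C_0^\infty((0,\infty))$. For a constant vector $d$ we have $\mathcal T_wd=-(-\Delta)^{-1}(d\cdot\nabla w)$. Integration by parts gives

$$
(\mathcal T_wd)(0)=-\int\frac{d\cdot x}{4\pi|x|^3}\,w\,dx=-\frac13\int_0^\infty rg(r)\,e_3\times d\,dr.\tag{5.6}
$$

Since $g$ is arbitrary, this identifies the contribution of each sphere to the convolution. The first and last members of (5.6) therefore also agree when $d$ is a bounded function of $r$.

Let $d_j(r)$ be the vector $e_1$ rotated about $e_3$ through the angle $-\epsilon_j\frac b3\int_r^\infty\psi(t)\,dt/t$. Then

$$
d_j(r)-e_1=-\epsilon_j\frac b3\int_r^\infty\frac{\psi(t)}t\,e_3\times d_j(t)\,dt,\qquad d_j(r)=-e_1+O(b)\quad(r\le1).\tag{5.7}
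$$

Put $\mathsf z_0=e_1+\sum_j(d_j(r_j)-e_1)$. It equals $d_j(r_j)$ on the support of the $j$-th vortex. For any compactly supported $G$ with $|G(x')|\le Cb/|x'|$,

$$
\Big|\int\mathsf k_0(x-x')G(x')\,dx'-\int_{|x'|>|x|}\mathsf k_0(-x')G(x')\,dx'\Big|\le Cb .
$$

Indeed, each integral over $|x'|<2|x|$ is $O(b)$, and elsewhere the kernels differ by at most $C|x||x'|^{-3}$. Applying this around each $a_j$ and using (5.6) and (5.7), we obtain $\mathcal T_{v_0}\mathsf z_0=\mathsf z_0-e_1+O(b)$ in $L^\infty$.

By Step 3, $\|\mathsf z-\mathsf z_0\|_\infty\le Cb$, and so $\kappa=2+O(b)$. We fix $b$ first, and then $\eta$ and $\theta_0$. $\square$

The Sobolev inequality in $L^{6,2}$ gives $\|\zeta\otimes v\|_2\le c_1\|v\|_{3,\infty}\|\nabla\zeta\|_2$ with an absolute constant $c_1$. We apply Proposition 5.1 with

$$
\varepsilon_0=(16c_1C_0)^{-1}.\tag{5.8}
$$

The quantities $v_0,f,N,R,\eta,\Lambda,U_0,\theta_0$ are now fixed.

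## 6. On the Mean Force Generated by a Vibrating Porous Medium

For an ellipsoid $K$ centered at the origin, let $\mathsf R(K)$ be its Stokes resistance matrix. Thus $\mathsf R(K)c$ is the force that $K$ exerts on a Stokes liquid when translating with velocity $c$. For a prolate spheroid with unit axis $d$, one has $\mathsf R=r_\perp I-(r_\perp-r_\parallel)d\otimes d$ with $0<r_\parallel<r_\perp$ [14].

We call a matrix field *admissible* if it is a finite sum $\sum_i\rho_i\mathsf R(K_i)$ with $0\le\rho_i\in C_0^\infty$.

**Lemma 6.1.** *There are an admissible field $M_0$ and a continuous function $\theta:[0,1]\to[-1,1]$, with $\theta(\beta_0)=1$ for some $\beta_0\in(0,1]$, such that the following holds. For $0<\beta\le1$, the system*

$$
\beta\partial_sW-\beta\cos s\,\partial_3W-\Delta W+\nabla q=\beta\cos s\,M_0e_3,\qquad\operatorname{div}W=0
$$

*has a smooth solution on $\mathbb R^3\times\mathbb T$ for which $W$ and each of its derivatives are $O((1+|x|)^{-3})$, uniformly in $\beta$, and*

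$$
-\overline{\int M_0W\,dx}=\theta(\beta)e_1 .\tag{6.1}
$$

*Proof.* Let $M_0$ be admissible, and use the operation $\flat$ with $A=1$. The equation becomes

$$
(\beta\partial_s-\Delta)W^\flat=\beta P\big[\cos s\,(M_0e_3)^\flat\big].
$$

The bracket is smooth, compactly supported and has zero average. If $F_n$ are its Fourier coefficients, we take $W^\flat=\sum_{n\ne0}\beta e^{ins}\mathsf E_{in\beta}*F_n$, where

$$
\mathsf E_\lambda(x)=\frac{e^{-\sqrt\lambda|x|}}{4\pi|x|}I+\frac1\lambda\nabla\nabla\frac{1-e^{-\sqrt\lambda|x|}}{4\pi|x|}.
$$

This formula gives $\beta|\mathsf E_{in\beta}(x)|\le C\min\{|x|^{-1},|x|^{-3}\}$, and the decay follows.

Let $\Theta(\beta)$ be the left side of (6.1) and $\mathsf g_j=\widehat{M_0e_j}$. We use $\cos s\,e^{-i\xi_3\sin s}=i\xi_3^{-1}\partial_se^{-i\xi_3\sin s}$ and expand the exponential in Bessel functions. Parseval's identity yields

$$
\Theta_j=-\frac1{(2\pi)^3}\int\frac{i\,\mathsf d_\beta(\xi)}{\xi_3}\,\mathsf g_j^*\cdot P\mathsf g_3\,d\xi,\qquad\mathsf d_\beta=\sum_{n\ne0}\frac{n^2\beta^2J_n(\xi_3)^2}{n^2\beta^2+|\xi|^4},
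$$

where the star denotes complex conjugation. The function $\mathsf d_\beta$ is even, and $0\le\mathsf d_\beta\le1-J_0(\xi_3)^2\le C|\xi_3|$. Hence $\Theta$ extends continuously to $[0,1]$ with $\Theta(0)=0$. Also $\Theta_3=0$, because its integrand is odd.

Now take

$$
M_0=\rho I+t\tau(e_1\otimes e_3+e_3\otimes e_1),
$$

where $0\le\rho\in C_0^\infty$ and $\tau\in C_0^\infty(\{\rho>0\})$ are even in $x_2$. Then $\Theta_2=0$. For small $t$ this field is admissible, as one sees by using three spheroids with axes $e_2$ and $(e_1\pm e_3)/\sqrt2$.

The quantity $\Theta_1(1)$ is a polynomial in $t$ whose linear coefficient is continuous in $\tau\in L^2$. The function $\partial_3\rho$ is an $L^2$ limit of permitted functions $\tau$, and for $\tau=\partial_3\rho$ this coefficient equals

$$
\frac1{(2\pi)^3}\int\mathsf d_1(\xi)\,|\widehat\rho(\xi)|^2\,\frac{\xi_3^2-\xi_1^2}{|\xi|^2}\,d\xi .
$$

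This is positive if $\rho\not\equiv0$ is stretched sufficiently in the direction $x_1$, since $\widehat\rho$ then concentrates near $\xi_1=0$. We can thus arrange $\Theta_1(1)\ne0$. Multiplying $M_0$ by a positive constant, and rotating it through $\pi$ about $e_3$ if necessary, we obtain $\max|\Theta_1|=\max\Theta_1=1$. We set $\theta=\Theta_1$. $\square$

For small $h>0$, let $x_j$ run through the points of $h(\mathbb Z+\frac12)^3$ at which $f\neq0$. There are $O(h^{-3})$ of them. If $x_j$ lies in the positive octant, let $O_j$ be the rotation about $e_3$ that takes $e_1$ to $f(x_j)/|f(x_j)|$. To a reflected point $Sx_j$ we assign the matrix $SO_j$. Define

$$
A=h^2,\qquad\mu_j=(h^3|f(x_j)|)^{1/2},\qquad M_h'=\sum_j\frac{\mu_j}{A^2}\,O_jM_0\Big(O_j^\top\frac{x-x_j}A\Big)O_j^\top,
$$

and $M_h=\eta NI+M_h'$. This is an admissible medium that satisfies (3.1) and vanishes near the coordinate planes. Moreover, $\|M_h'\|_1\le Ch^{1/2}$. The parameters will range over

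$$
\mathcal P_A=\{(U,\omega,m):0\le U\le U_0,\ A^{-1/2}\le\omega\le A^{-2},\ m>0\}.
$$

**Proposition 6.1.** *For the media $M_h$ and each $G\in Z_0$,*

$$
\lim_{h\to0}\ \sup_{\mathcal P_A}\big\|\mathfrak h+\mathcal SG-\mathcal S_U^\infty\big(\theta(A^2\omega)\nabla v_0+G\big)\big\|_Y=0 .
$$

*Proof.* It suffices to consider sequences $h\to0$, with parameters in $\mathcal P_A$, along which $U$ and $\beta=A^2\omega$ converge. Note that $\omega\to\infty$.

*Step 1: the leading oscillation.* Set

$$
w=\sum_j\frac{\mu_j}A\,O_jW\Big(O_j^\top\frac{x-x_j}A,\,s+s_j\Big),
$$

where $s_j=0$ if $O_je_3=e_3$, and $s_j=\pi$ otherwise. This field is invariant under all the $\Sigma_i$ and solves

$$
\omega\partial_sw-V\partial_3w-\Delta w+\nabla q=VM_h'e_3 .
$$

For any $x$, the sum of $(1+|x-x_j|/A)^{-3}$ over all $x_j$ but a nearest one is $O(h^3|\log h|)$. Therefore, for $i\le2$ and all $s$,

$$
\|\partial_s^iw\|_\infty\le Ch^{-1/2},\qquad\|\partial_s^iw\|_{6/5}\le Ch^{-3}h^{-1/2}A^{5/2}=Ch^{3/2}.
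$$

Interpolation gives $\|\partial_s^iw\|_4^4\le Ch^{2/5}$. Thus $(w,0)\to0$ in $Y$ and $\|w\|_{(2)}\to0$.

The field $M_h'\partial_s^iw$ is bounded by $Ch^3A^{-3}$ and supported in the balls $|x-x_j|\le CA$. Estimating its Newtonian energy, we find

$$
\|M_h'\partial_s^iw\|_{-1}^2\le Ch^6\Big(h^{-3}A^{-1}+\sum_{j\ne j'}|x_j-x_{j'}|^{-1}\Big)\le C.\tag{6.2}
$$

For solenoidal $\varphi\in C_0^\infty$, let $\varphi^\sharp(x,s)=\varphi(x+A\sin s\,e_3)$. On the $j$-th ball, $\varphi^\sharp=\varphi(x_j)+O(A)$, and the other summands of $w$ are $o(h^{-1/2})$. Hence (6.1) gives

$$
-\overline{(M_h'w,\varphi^\sharp)}=\theta(\beta)\sum_jh^3f(x_j)\cdot\varphi(x_j)+o(1)=\theta(\beta)(f,\varphi)+o(1).\tag{6.3}
$$

*Step 2: weak convergence of the remainder.* Write $\mathfrak h+\mathcal SG=(w,0)+z$, with $z=(\zeta,\gamma)$. By symmetry, $\int(M_h)_{13}=0$ and $(M_hw,e_1)=0$. So $z$ solves (3.2) with

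$$
\langle F,\Phi\rangle=(G-Ue_1\otimes w,\nabla\varphi)-(M_hw,\varphi)+\eta V(Ne_3,\varphi).
$$

The last two terms are local, and the last one is of type $g_2$, with $|V|\le\sqrt\omega$. By (6.2), $D_2(F)$ is bounded. Lemmas 3.1 and 3.2 show that $[z]_2$ is bounded, that $z$ is bounded in $H^2(H^1\times\mathbb R)$, and that $\|\tilde\zeta\|_{(0)}\to0$. Furthermore,

$$
\|M_h'(\zeta-\gamma e_1)\|_1\le C\|M_h'\|_1^{1/2}\mathfrak a(z,z)^{1/2}\to0\qquad\text{uniformly in }s.\tag{6.4}
$$

Testing with $(0,\tilde\gamma)$ gives

$$
\eta\,\overline{\tilde\gamma^2}=\eta\,\overline{\tilde\gamma\langle\tilde\zeta\cdot e_1\rangle}+\overline{\tilde\gamma\,(M_h'(\zeta-\gamma e_1),e_1)},
$$

so $\tilde\gamma\to0$.

Next test with $(\varphi^\sharp,\varphi_B)$, where $\varphi_B$ is constant, and average. The terms containing $\omega\partial_s-V\partial_3$ and $m$ vanish. So does $\overline{V(Ne_3,\varphi^\sharp)}$, which is the average of $\cos s$ times a function of $\sin s$. By (6.3) and (6.4), every weak limit of $z$ solves the same steady linear problem as every weak limit of

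$$
(v,\Gamma):=\mathcal S_U^\infty(\theta(\beta)\nabla v_0+G).
$$

By uniqueness, $z-(v,\Gamma)\rightharpoonup0$. In particular, $\zeta^\flat-v\to0$ in $L^2(B_{R+3}\times\mathbb T)$.

*Step 3: strong convergence.* The functional $(\nabla v_0,\nabla\varphi)$ is local. Hence Lemma 2.2 applies to $\zeta^\flat-v$ with the tensor $G^\flat-G-Ue_1\otimes w^\flat$. This tensor tends to zero in $|\cdot|^*$, by (2.1), the continuity of translations in $L^2$, and Step 1.

Letting $h\to0$ and then $K\to\infty$ in (2.2), we get $|\zeta^\flat-v|_*\to0$. By (2.1), $|\zeta-v|_*\to0$, and Lemma 2.1(b) completes the proof. $\square$

## 7. On the Replacement of the Porous Medium by a Solid Body

Let $\mathcal D$ be the linear span of a countable set of solenoidal $C_0^\infty$ fields that is dense in $H^1_\sigma$. The first half of the next proof is the classical construction of oscillating test functions [2, 5, 12]. We include it because we also need the obstacle to be connected and symmetric.

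**Lemma 7.1.** *Let $M=M_h$, with associated form $\mathfrak a$. There are symmetric bodies $\mathscr B_l\subset B_R$, diffeomorphic to a closed ball, with $|\mathscr B_l|\to0$ and associated spaces $\mathbb V_l$, having the following properties.*

*(a) For each $\Phi=(\varphi,\varphi_B)\in\mathcal D\times\mathbb R$ and large $l$, there are $(\varphi_l,\varphi_B)\in\mathbb V_l$ such that $\varphi_l\to\varphi$ strongly in $L^2$ and weakly in $H^1$, and*

$$
(\nabla u_l,\nabla\varphi_l)\to\mathfrak a((u,\gamma),\Phi)
$$

*whenever $(u_l,\gamma_l)\in\mathbb V_l$, $u_l\rightharpoonup u$ in $\dot H^1$ and $\gamma_l\to\gamma$.*

*(b) For large $l$, the body $\mathscr B_l$ satisfies (3.1) with constant $2\Lambda$.*

*Proof.* In the positive octant write $M=\sum_{i=1}^I\rho_i\mathsf R(K_i)$. Put $\varepsilon=1/l$. At each point $x\in\varepsilon(\mathbb Z^3+\frac iIe_1)$ of this octant where $\rho_i(x)>0$, place the particle $x+\varepsilon^3\rho_i(x)K_i$. Add all reflected particles, and a central ball of radius $\varepsilon^4$. Denote the particles by $p_j+\alpha_jK_j$. The balls of radius $\varepsilon'=\varepsilon/(3I)$ about the points $p_j$ are disjoint.

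Let $(\mathsf w_j,\mathsf q_j)$ be the decaying Stokes flow with $\mathsf w_j=c_j:=\varphi(p_j)-\varphi_Be_1$ on the $j$-th particle. Cut off both functions in the annulus $\varepsilon'/2<|x-p_j|<\varepsilon'$, and restore the divergence there by Bogovskii's operator. Call the result $(w_j,q_j)$.

On the annulus, $|\nabla^i\mathsf w_j|\le C\varepsilon^{2-i}$ and $|\nabla^i\mathsf q_j|\le C\varepsilon^{1-i}$. Thus, outside the particle, $\mathsf r_j=-\Delta w_j+\nabla q_j$ is supported in the annulus and satisfies $\|\mathsf r_j\|_2^2\le C\varepsilon^3$. Balance of forces gives $\int\mathsf r_j=-\alpha_j\mathsf R(K_j)c_j$. Consequently,

$$
\sum_j\mathsf r_j\rightharpoonup-M(\varphi-\varphi_Be_1)\quad\text{in }L^2 .
$$

Also, $\sum w_j$ is bounded in $H^1$ and tends to zero in $L^2$.

Formula (2.3), centered at $p_j$ and used at scale $\alpha_j$, gives a solenoidal field $w_j'$ equal to $\varphi-\varphi(p_j)$ on the particle. It is supported in a ball of radius $C\alpha_j$ and has bounded gradient, so $\sum w_j'\to0$ in $H^1$. The field $\varphi_l=\varphi-\sum(w_j+w_j')$ equals $\varphi_Be_1$ on all particles. If $u_l=\gamma_le_1$ on them, then

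$$
(\nabla u_l,\nabla\varphi_l)=(\nabla u_l,\nabla\varphi)-\Big(\sum_j\mathsf r_j,\,u_l-\gamma_le_1\Big)+o(1).
$$

Rellich's theorem now gives (a) for the union of the particles.

We next connect the particles, with $l$ fixed. Join the central ball to each particle of the positive octant by pairwise disjoint smooth arcs lying in that octant and in $B_R$. The arcs meet the particles only at their end points, and transversally. Add the reflected arcs, and let $\mathscr T$ be the union of all arcs and particles.

We claim that an arbitrarily small solenoidal perturbation in $H^1$ makes $\phi=\varphi_l-\varphi_Be_1$ vanish near $\mathscr T$. By the density theorem for solenoidal fields [7, Section III.4], we may assume that $\phi$ is smooth and vanishes near the particles. Write $\phi=\operatorname{curl}\Pi$. Near each particle, $\Pi$ is a gradient. Since $\mathscr T$ has no cycles, there is a smooth function $g$ near $\mathscr T$ with $\nabla g=\Pi$ near the particles and at all points of the arcs. Hence $|\Pi-\nabla g|\le Cd$, where $d$ is the distance to the arcs.

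Let $\chi_\delta$ be a logarithmic cutoff, equal to $1$ for $d<\delta^2$ and to $0$ for $d>\delta$, with $|\nabla^i\chi_\delta|\le Cd^{-i}/|\log\delta|$ for $i=1,2$. Then

$$
\|\operatorname{curl}(\chi_\delta(\Pi-\nabla g))\|_{H^1}^2\le C/|\log\delta| .
$$

Subtracting this field from $\phi$ proves the claim.

Apply the claim, with error at most $1/l$, to $\Phi=(0,1)$ and to the first $l$ generators of $\mathcal D\times\{0\}$. Then thicken the arcs symmetrically and round off the junctions, staying inside the neighborhoods so obtained. The resulting body $\mathscr B_l$ contains the particles and is a boundary connected sum of balls, hence a ball. Its volume can be made to tend to zero. This proves (a).

If (b) failed, along a subsequence there would be $(u_l,1)\in\mathbb V_l$ with $\|\nabla u_l\|_2\le1/(2\Lambda)$ and $u_l\rightharpoonup u$ in $\dot H^1$. Put $y=(u,1)$. Expanding $\|\nabla(u_l-\varphi_l)\|_2^2\ge0$ and using (a), we get

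$$
(2\Lambda)^{-2}\ge2\mathfrak a(y,\Phi)-\mathfrak a(\Phi,\Phi).
$$

Letting $\Phi\to y$ in $\dot H^1\times\mathbb R$ contradicts (3.1). $\square$

**Theorem 7.1.** *There are amplitudes $A_n\to0$ and symmetric bodies $\mathscr B_n\subset B_R$, diffeomorphic to a closed ball, such that $|\mathscr B_n|\to0$, (3.1) holds with constant $2\Lambda$, and*

$$
\sup_{\mathcal P_{A_n}}\big\|\mathfrak h_n+\mathcal S_nG-\mathcal S_U^\infty\big(\theta(A_n^2\omega)\nabla v_0+G\big)\big\|_Y\to0\tag{7.1}
$$

*uniformly for $G$ in compact subsets of $Z_0$.*

*Proof.* Fix $h$ and $G\in Z_0$. We first show that $\mathfrak h+\mathcal SG$ for the bodies of Lemma 7.1 converges in $Y$ to the same quantity for $M_h$, uniformly on $\mathcal P_A$.

Take parameters with $(U_l,\omega_l)$ convergent and $m_l\to m\in[0,\infty]$. After subtracting $(V\Psi,0)$, both sequences of solutions are bounded in $H^2(H^1\times\mathbb R)$. Test the equations for the bodies with $(\varphi_l,\varphi_B)$ times a smooth function of $s$, and use Lemma 7.1(a) for each $s$. There are two cases.

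- If $m<\infty$, the weak limits of both sequences solve (3.2) for $M_h$, with mass $m$ and the same data.
- If $m=\infty$, both limits have constant $\gamma$, by (3.3). They satisfy the averaged equation for all test pairs with constant $\varphi_B$.

In either case the difference of the limits is an admissible test pair, and the energy identity shows that it vanishes. Lemma 2.2, applied to the difference of the two sequences with zero tensor, and Lemma 2.1(b) then give convergence in $Y$.

Now let $G_0=0,G_1,G_2,\dots$ be dense in $Z_0$, and let $h_n\to0$. Choose $\mathscr B_n$ so that the above difference is at most $1/n$ for $h=h_n$ and $G=G_0,\dots,G_n$. Proposition 6.1 gives (7.1) for every $G_i$. The uniform boundedness of $\mathcal S_n$ and $\mathcal S_U^\infty$ gives the full statement. $\square$

## 8. Bifurcation to Flight

We now work with the bodies of Theorem 7.1. Constants and the symbol $o(1)$ are uniform on $\mathcal P_{A_n}$. We write $y_*=(v,\Gamma)(U,\theta(A_n^2\omega))$ for the solution of Proposition 5.1.

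We begin with an estimate for $z=(\zeta,\sigma)\in H^1(\mathbb V)$. Since

$$
-(\tilde\sigma e_1\otimes v,\nabla\varphi)=\tilde\sigma(\partial_1v,\varphi)_\Omega+\tilde\sigma\varphi_B(\partial_1v,e_1)_{\mathscr B_n},
$$

we have $D_1(\tilde\sigma e_1\otimes v)\le C(\omega^{-1/2}+|\mathscr B_n|^{1/2})[z]=o(1)[z]$. Together with (5.8), this gives, for large $n$,

$$
C_0D_1(\zeta\otimes v+v\otimes\zeta-\tilde\sigma e_1\otimes v)\le\tfrac14[z].\tag{8.1}
$$

**Lemma 8.1.** *For large $n$ and all $(U,\omega,m)\in\mathcal P_{A_n}$, equation (3.5) has a solution $y_U=(u_U,\gamma_U)\in X$ with $\|y_U-y_*\|_Y=o(1)$. For fixed $n$ and $m$, it is weakly continuous in $X$ as a function of $(U,\omega)$. The solution $y_0$ is hovering.*

*Proof.* Let $X_n=X\cap H^1(\mathbb V)$ and $\mathcal Kz=\mathcal S_n(Q(z,y_*)+Q(y_*,z))$. The tensor appearing here is the one in (8.1), so $[\mathcal Kz]\le\frac14[z]$. Its average is bounded in $L^{6/5}$ by $2\|v\|_2\|\bar\zeta\|_3\le C\|z\|_X^{1/2}[z]^{1/2}$. Lemma 3.2 and Young's inequality therefore give

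$$
\|\mathcal Kz\|_X\le\tfrac14\|z\|_X+C_2[z].
$$

In the equivalent norm $\|z\|_X+4C_2[z]$, the operator $\mathcal K$ has norm at most $1/2$ on $X_n$.

Set $y^{\rm a}=\mathfrak h_n+\mathcal S_n(v\otimes v)$. The tensors $v\otimes v$ form a compact subset of $Z_0$, so $\|y^{\rm a}-y_*\|_Y=o(1)$ by (5.1) and (7.1). For $y=y^{\rm a}+z$, equation (3.5) reads

$$
z=\mathcal S_n\big(Q(y^{\rm a}+z,y^{\rm a}+z)-Q(y_*,y_*)\big).
$$

By Lemma 2.1(a), for large $n$ the right side has Lipschitz constant at most $3/4$ on a closed ball of $X_n$ of fixed small radius. Its value at $z=0$ is $o(1)$. It therefore has a unique fixed point in that ball, and this fixed point is $o(1)$.

Now fix $n$ and $m$, and let $(U,\omega)$ converge. The pairs $y^{\rm a}$ are bounded in $X$ and converge weakly, by uniqueness for the linear problem. Any weak limit of the fixed points lies in the ball and, by local compactness, solves the limiting equation. This proves continuity. For $U=0$, uniqueness gives $\Sigma_1$-invariance. $\square$

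Choose $\beta_1\in(0,\beta_0)$ such that $\theta\ge\theta_0$ on $[\beta_1,\beta_0]$, and put

$$
\mathcal L(z)=\zeta\otimes u_0+u_U\otimes\zeta-\tilde\sigma e_1\otimes u_U .
$$

For large $n$ and small $U$, both $u_0$ and $u_U$ are close to $v$ in $H^1(L^2\cap L^4)$. Hence (8.1) implies

$$
C_0D_1(\mathcal L(z))\le\tfrac12[z].\tag{8.2}
$$

**Lemma 8.2.** *There is $U_1\in(0,U_0)$ such that the following holds for large $n$, $0\le U\le U_1$ and $\lambda\ge0$. If $z=(\zeta,\sigma)\in H^1(\mathbb V)$ solves (3.2) with*

$$
F=\mathcal L(z)-e_1\otimes u_0,\tag{8.3}
$$

*then $[z]\le C$. If, in addition, $A_n^2\omega\in[\beta_1,\beta_0]$ and $\lambda(1+m)\le U_1$, then $\bar\sigma>1$.*

*Proof.* The bound follows from (3.3) and (8.2). For the second statement it suffices to consider a sequence along which $n\to\infty$, $U\to0$, $\lambda(1+m)\to0$ and $\theta(A_n^2\omega)\to\theta_\infty\ge\theta_0$. Let $v=v(0,\theta_\infty)$, and let $\zeta_*,\kappa,G_*$ be as in (5.2). We show that $\bar\sigma\to\kappa$.

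Given $\varepsilon>0$, choose $G\in Z_0$ with $\|G-G_*\|_2\le\varepsilon$, and put $(\zeta^\infty,\sigma^\infty)=\mathcal S_0^\infty G$. Then $\|\zeta^\infty-\zeta_*\|_6+|\sigma^\infty-\kappa|\le C\varepsilon$.

Let $z^1$ solve (3.2) with $F=G$, and set $e=z^1-\mathcal S_nG$. The energy identity gives

$$
\overline{\mathfrak a(e,e)}\le\tfrac\lambda4\overline{\langle\mathcal S_nG,\mathcal S_nG\rangle_m}\to0 .
$$

Since $[e]_2$ is bounded, $[e]\to0$. By (7.1), $\mathcal S_nG-\mathcal S_U^\infty G\to0$ in $Y$. Finally, $\mathcal S_U^\infty G-\mathcal S_0^\infty G$ solves the steady problem with datum $-Ue_1\otimes\zeta^\infty$, and so tends to zero in $L^6\times\mathbb R$. Thus $z^1\to(\zeta^\infty,\sigma^\infty)$ in $H^1((L^4+L^6)\times\mathbb R)$.

It follows that

$$
\mathcal L(z^1)-e_1\otimes u_0-G\to(\zeta^\infty-e_1)\otimes v+v\otimes\zeta^\infty-G\qquad\text{in }H^1(L^2),
$$

and the limit has norm at most $C\varepsilon$. The pair $z-z^1$ solves (3.2) with the tensor on the left plus $\mathcal L(z-z^1)$. By (8.2), $\limsup[z-z^1]\le C\varepsilon$. By (3.1), $\limsup|\bar\sigma-\kappa|\le C\varepsilon$. Since $\varepsilon$ is arbitrary and $\kappa\ge3/2$, the lemma follows. $\square$

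We can now prove the main result.

**Theorem 8.1.** *There exist a symmetric body $\mathscr B$, diffeomorphic to a closed ball, an amplitude $A>0$, and frequencies $0<\omega_1<\omega_2<\omega_3$, such that the following properties hold for every mass $m>0$.*

*(a)* Hovering. *For each $\omega\in(0,\omega_3]$ there is a hovering motion $y_0(\omega)=(u_0,0)$. For $\omega\le\omega_1$ it is the only periodic motion.*

*(b)* Flight. *For each $\omega\in[\omega_2,\omega_3]$ there are two flights, which are mirror images of each other. Their mean speed is bounded below by a positive constant independent of $\omega$ and $m$.*

*(c)* Bifurcation. *There is a set of pairs $(\omega,y)$, with $y$ a flight at frequency $\omega$, that is connected in $\mathbb R\times C(\mathbb T;L^2_{\rm loc}\times\mathbb R)$ and contains a point with $\omega=\omega_3$. Its closure contains $(\omega_c,y_0(\omega_c))$ for some $\omega_c\in[\omega_1,\omega_2]$. Along this set, for small $|\bar\gamma|$,*

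$$
\|\nabla(u-u_0(\omega))\|_{(1)}+\|\gamma\|_{H^1}\le C|\bar\gamma| .
$$

*(d)* Instability. *For each $\omega\in[\omega_2,\omega_3]$, the equations of motion linearized at $y_0(\omega)$ have a solution $e^{\lambda t}(\zeta(x,\omega t),\sigma(\omega t))$ with $\lambda>0$, $(\zeta,\sigma)\in H^1(\mathbb V)$ and $\bar\sigma=1$.*

*Proof.* Fix a large $n$, and set

$$
\mathscr B=\mathscr B_n,\qquad A=A_n,\qquad\omega_1=A^{-1/2},\qquad\omega_2=\beta_1A^{-2},\qquad\omega_3=\beta_0A^{-2}.
$$

For $\omega\le\omega_1$ we have $A\max\{\omega^{1/4},\omega^{3/2}\}\le A^{1/4}$. So (a) follows from Theorem 4.1 and Lemma 8.1.

On $[0,U_0]\times[\omega_1,\omega_3]$ consider the continuous function

$$
\Xi(U,\omega)=\bar\gamma_U-U .
$$

By (3.5), each zero with $U>0$ yields a flight. Since $|\Gamma|\le U_0/2$, we have $\Xi(U_0,\omega)<0$. By (a), $\Xi(\cdot,\omega_1)$ has no positive zero, so it is negative on $(0,U_0]$.

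Subtracting the equations for $y_U$ and $y_0$, we see that $z=(y_U-y_0)/U$ solves (3.2), (8.3) with $\lambda=0$. Lemma 8.2 gives $[y_U-y_0]\le CU$ for $U\le U_1$, and

$$
\Xi>0\quad\text{on }(0,U_1]\times[\omega_2,\omega_3].\tag{8.4}
$$

Part (b) follows from the intermediate value theorem and the symmetry $\Sigma_1$.

For $0<\delta<U_1$, consider the rectangle $[\delta,U_0]\times[\omega_1,\omega_3]$. The zero set of $\Xi$ separates the corner $(\delta,\omega_3)$ from the opposite corner. Since a rectangle is unicoherent, some component of the zero set separates them as well. This component avoids the sides $U=U_0$ and $\omega=\omega_1$, so it meets both $U=\delta$ and $\omega=\omega_3$.

Take a Hausdorff limit of these continua as $\delta\to0$. It is a continuum of zeros that meets $U=0$ and $\omega=\omega_3$. By (8.4), it avoids $[0,U_1)\times(\omega_2,\omega_3]$. Consider the component of its part in $\{U>0\}$ that contains a chosen point with $\omega=\omega_3$. By the boundary bumping theorem for continua, the closure of this component contains a point $(0,\omega_c)$. Its image under $(U,\omega)\mapsto(\omega,y_U)$ has the properties stated in (c), by Lemma 8.1 and the bound $[y_U-y_0]\le CU$.

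Finally, let $U=0$ and $\omega\in[\omega_2,\omega_3]$. By Lemma 3.1 and (8.2), problem (3.2), (8.3) has a unique solution $(\zeta_\lambda,\sigma_\lambda)$ for each $\lambda>0$. Weak compactness and uniqueness show that $\bar\sigma_\lambda$ is continuous in $\lambda$. It exceeds $1$ for small $\lambda$, by Lemma 8.2. It tends to $0$ as $\lambda\to\infty$, because (3.3) gives $\lambda m\overline{\sigma_\lambda^2}\le C$.

Thus $\bar\sigma_\lambda=1$ for some $\lambda>0$. For this value, the tensor (8.3) equals $(\zeta_\lambda-\sigma_\lambda e_1)\otimes u_0+u_0\otimes\zeta_\lambda$. Then (3.2) is exactly the weak form of the linearized equations for $e^{\lambda t}(\zeta_\lambda,\sigma_\lambda)$, which proves (d). $\square$

**Remark 8.1.** All the motions constructed are $\Sigma_2$-invariant. The liquid therefore exerts no force along $e_2$ and no torque about the $x_3$-axis. They remain solutions if a homogeneous $\mathscr B$ is also free to move along $e_2$ and to turn about the vertical. By $\Sigma_3$-invariance, the horizontal velocity repeats itself every half stroke.
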